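\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lm}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\FF}{\mathbb F}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\bK}{\mathbf K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Serrin's problem in hyperbolic spaces]{Symmetry and stability for Serrin's overdetermined problem in complex and quaternionic hyperbolic spaces}
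\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study positive solutions of $\Delta u+f(u)=0$, with $f$ locally Lipschitz, in the complex and quaternionic hyperbolic spaces of dimension $n\ge n_0$, where $n_0$ is an absolute constant. These spaces have no reflections in hypersurfaces, so the method of moving planes cannot be used. We prove that Serrin's overdetermined problem is solvable in a bounded domain only if the domain is a geodesic ball, and we prove the Gidas--Ni--Nirenberg symmetry theorem in balls and, for decaying solutions, in the whole space. Serrin's theorem thus holds in all but finitely many rank one symmetric spaces of noncompact type. We also obtain the stability estimate $r_e-r_i\le C\,[u_\nu]_{\pa\Om}$. The proof deforms the level sets of $u$ by means of a quasilinear elliptic equation built from Killing fields.
\end{abstract}

\maketitle

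\section{Introduction}
Let $\Om$ be a bounded domain in a Riemannian manifold and let $f:[0,\infty)\to\mathbb R$ be locally Lipschitz. Serrin's problem asks for which $\Om$ one can solve
\begin{gather}
\Delta u+f(u)=0\ \text{ and }\ u>0\ \text{ in }\Om,\qquad u=0\ \text{ on }\pa\Om,\label{s1}\\
|\na u|=c>0\ \text{ on }\pa\Om.\label{s2}
\end{gather}
In Euclidean space $\Om$ must be a ball \cite{Se}, and in a ball every solution of \eqref{s1} is radial \cite{GNN}. Both theorems were proved by the method of moving planes.

That method also gives stability. Let $r_i\le r_e$ be the radii of concentric balls with $B_{r_i}\subset\Om\subset B_{r_e}$. Aftalion, Busca and Reichel \cite{ABR} bounded $r_e-r_i$ by a logarithmic function of the deviation from \eqref{s2}. Ciraolo, Magnanini and Vespri \cite{CMV} bounded it, for a class of domains containing the convex ones, by a power of
\[
[u_\nu]_{\pa\Om}=\sup_{x\ne y\in\pa\Om}\frac{|u_\nu(x)-u_\nu(y)|}{\dist(x,y)}.
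\]
A second approach, started by Weinberger \cite{We}, uses integral identities and gives very good estimates when $f$ is constant \cite{BNST,Fe,MP}. As pointed out in \cite{CMV}, it is tied to that special nonlinearity, whereas moving planes handle every $f$.

Moving planes are in turn tied to the ambient space. They work in real hyperbolic space and in the hemisphere \cite{Mo,KP}, where Weinberger's approach is also available for a particular $f$ \cite{CV}. The next natural spaces are the hyperbolic spaces $\FF H^n$ over $\FF=\mathbb C$ or $\mathbb H$. They are isotropic, so that radial solutions of \eqref{s1} have constant normal derivative. For $n\ge2$, however, they have no totally geodesic hypersurfaces to reflect in, and no conformal vector fields other than Killing fields.

In these spaces symmetry has been obtained for minimizers, or under extra assumptions. Spheres are local minimizers of the isoperimetric problem \cite{Si}, and a proof that they are global minimizers is given in the preprint \cite{Ka}. Closed embedded hypersurfaces of constant mean curvature in $\mathbb CH^n$ are spheres if they are Hopf hypersurfaces \cite{Wa}. We know of no earlier version of the theorems of \cite{Se} or \cite{GNN} in $\FF H^n$; for Serrin's theorem this is so even if $f\equiv1$. Our result for smooth domains reads as follows.

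\begin{theorem}\label{th:intro}
There is an absolute constant $n_0$ with the following property. Let $\FF\in\{\mathbb C,\mathbb H\}$ and $n\ge n_0$. Let $\Om\subset\FF H^n$ be a bounded domain of class $C^2$ and let $f$ be locally Lipschitz.

If $u\in C^2(\overline\Om)$ solves \eqref{s1}--\eqref{s2}, then $\Om$ is a geodesic ball and $u$ is radial.
\end{theorem}

Nothing is assumed on the size, convexity or topology of $\Om$, or on the sign of $f$. The main result, Theorem \ref{th:main}, needs no regularity of $\pa\Om$ and also contains the Gidas--Ni--Nirenberg theorems. Corollary \ref{cor:stab} gives the estimate of \cite{CMV} in these spaces, with exponent $1$ and without convexity.

We differentiate the energy of $u$ along a deformation that preserves the volume of every superlevel set. This principle comes from Brock's continuous Steiner symmetrization \cite{Br}. Here the velocity of each level set is found by solving an auxiliary Dirichlet problem, as in Reilly's method \cite{Re}. Its Euclidean analogue is the velocity of a Hele-Shaw flow with drift (see \cite{AKY}), and for the Euclidean torsion problem the resulting flux is the boundary term in the identity of \cite{MP}. We claim no novelty for the flat case. The work lies in finding the auxiliary equation in curved space and in proving a pointwise inequality for its solutions. That inequality combines a $P$-function of Weinberger's type with the flux of Killing fields (compare \cite{KKS}), in the spirit of the divergence identities of \cite{JL}.

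Section \ref{sec:2} introduces the auxiliary equation and states the main result. Section \ref{sec:3} proves the pointwise inequality; it is the only place where $n$ must be large. Section \ref{sec:4} derives symmetry and stability.

\section{Remarks on hyperbolic spaces and statement of the main result}\label{sec:2}

Let $X=\FF H^n$, with sectional curvatures in $[-4,-1]$, and set
\[
d=\dim_{\mathbb R}\FF\in\{2,4\},\qquad m=d(n-1).
\]
For $y\in\FF$ we write $\im y=(y-\bar y)/2$. Scalars act on the right, and $*$ denotes the conjugate transpose.

The points of $X$ are the positive lines of $\FF^{n+1}$ for the form $|Z_0|^2-\sum_{l\ge1}|Z_l|^2$. An orthonormal frame whose first vector spans $x$ identifies $T_xX$ with $\FF^n$, so that $\ip e{e'}=\re e^*e'$ and $\exp_x(re)$ is spanned by $(1,e\tanh r)$ when $|e|=1$. In such a frame an element of $\mathfrak g=\mathfrak{su}(1,n)$ or $\mathfrak{sp}(1,n)$ has the form
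\[
\bK=\begin{pmatrix}-k&K^*\\K&N\end{pmatrix},\qquad\bar k=-k,\quad N^*=-N,
\]
with $\tr N=k$ if $\FF=\mathbb C$. The block $K$ is the value at $x$ of the Killing field generated by $\bK$. Transporting the frame by transvections gives
\begin{equation}\label{kill}
\na_eK=Ne+ek,\qquad\na_eN=Ke^*-eK^*,\qquad\na_ek=e^*K-K^*e.
\end{equation}

For $o\in X$ let $r=\dist(x,o)$, $\nu=\na r$, and
\[
t=\tanh r,\quad s=t^2,\quad\ka=1-s,\quad\psi=\cosh^2r=1/\ka,\quad z=t\nu,\quad p=\tfrac12\na\psi=\psi z.
\]
Let $\Pi=I-\nu\nu^*$. Vectors in the range of $\Pi$ are called \emph{horizontal}, and those in $\nu\im\FF$ \emph{vertical}. We have $\na_e\nu=e/t$ for horizontal $e$ and $\na_e\nu=(1+s)e/t$ for vertical $e$. The sphere of radius $r$ therefore has mean curvature
\[
H(r)=D(s)/t,\qquad D=D(s)=m+(d-1)(1+s).
\]
For fixed $x$, the map $o\mapsto p$ is a diffeomorphism of $X$ onto $T_xX$. We regard functions of $(x,o)$ also as functions of $(x,p)$.

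Fix a point $q\in X$, and let $\phi$ and $\rho$ be defined from $q$ as $\psi$ and $z$ are defined from $o$. Put
\[
\rho=\nu\rho_0+\eta,\quad\eta=\Pi\rho,\quad w=z^*\rho=t\rho_0,\quad g=1-w,\quad\ep=\sqrt{1-|w|^2},\quad\lambda=\re(g\bar w).
\]
Since $|\rho|<1$, we have
\begin{equation}\label{elem}
2\re g=\ep^2+|g|^2,\qquad2\lambda=\ep^2-|g|^2,\qquad|\eta|\le\ep,\qquad\ka\le\ep^2\le2|g|\le4.
\end{equation}
The orthogonal projection onto the line $o$ is $\mathbf o=\psi\binom1{-z}(1\ \,z^*)$, and similarly for $\mathbf q$. The commutator $\bK_o=[\mathbf q,\mathbf o]\in\mathfrak g$ has blocks
\[
k=\phi\psi(g-\bar g),\qquad K=\phi\psi(zg-\rho\bar g),\qquad N=\phi\psi(zg\rho^*-\rho\bar gz^*).
\]
It generates a translation that moves $o$ towards $q$. We define
\[
Y(x,p)=\phi\psi(zg-\rho\bar g),\qquad A=\pa_pY.
\]

Let $p\neq0$ and $b\in T_xX$, and let a dot denote the derivative with respect to $p$ in the direction $\psi b$. Define $P\in\mathbb R$, $\zeta,\chi\in\FF$ and a horizontal vector $h$, all linear in $b$, by
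\[
\dot\psi=\psi P,\qquad\dot z=\nu\zeta+h,\qquad(\psi g)^{\displaystyle\cdot}=\psi\chi.
\]
From $p=\psi z$ and $\psi\ka=1$ we get
\begin{equation}\label{rel}
\begin{gathered}
h=\Pi b,\qquad\nu^*b=\zeta+tP,\qquad\ka P=\dot s=2t\re\zeta,\qquad P=\frac{2t}{1+s}\ip b\nu,\\
\chi=P-b^*\rho=gP-\bar\zeta\rho_0-h^*\eta.
\end{gathered}
\end{equation}
With $\pi=t\chi+\zeta g$ and $y=\nu\pi+hg$, the blocks of $\dot\bK_o/(\phi\psi)$ are
\begin{equation}\label{dotK}
k=\chi-\bar\chi,\qquad K=y-\rho\bar\chi=Ab/\phi,\qquad N=y\rho^*-\rho y^*.
\end{equation}

\begin{lm}\label{lm:ell}
We have $\ip{Ab}b=\phi\,\fa(b)$, where
\[
\fa(b)=|\chi|^2+|\zeta|^2+t\re(\zeta h^*\eta)+\tfrac12(\ep^2+|g|^2)|h|^2.
\]
Moreover,
\begin{gather}
\fa(b)\ge|\chi|^2+\bigl|\zeta+\tfrac t2\eta^*h\bigr|^2+\bigl(\tfrac14\ep^2+\tfrac12|g|^2\bigr)|h|^2,\label{a1}\\
\fa(b)\ge|\chi|^2+\tfrac12|\zeta|^2+\tfrac12|g|^2|h|^2,\label{a2}\\
\ip{Ab}{b'}^2\le Q\,\phi^2\,\fa(b)\,\fa(b'),\qquad Q=1+\bigl(\sqrt{2/\ka}+\tfrac{15}2t\bigr)^2.\label{a3}
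\end{gather}
\end{lm}

\begin{proof}
By \eqref{rel} and \eqref{dotK},
\[
\phi^{-1}\ip{Ab}{b'}=\re\bigl[(\bar\zeta'+tP')(t\chi+\zeta g)+h'^*hg-(P'-\chi')\bar\chi\bigr].
\]
Here $P'$ occurs only through $\ka P'$ and $gP'$. Substituting for these from \eqref{rel} gives
\[
\phi^{-1}\ip{Ab}{b'}=\re\bigl[\chi'\bar\chi+\bar\zeta'\zeta+h'^*hg+(\zeta\bar\zeta'-\bar\zeta'\zeta)w+t(\zeta\chi'-\zeta'\chi)+t\zeta h'^*\eta\bigr].
\]
For $b'=b$ this is $\fa(b)$, and \eqref{a1}, \eqref{a2} follow from $|\eta|\le\ep$.

If $\fa(b)=\fa(b')=1$, the skew part of this bilinear form is at most
\[
|g||h||h'|+t\bigl(2|\zeta||\zeta'|+|\zeta||\chi'|+|\zeta'||\chi|\bigr)+\tfrac t2\ep\bigl(|\zeta||h'|+|\zeta'||h|\bigr).
\]
By \eqref{a1} and \eqref{a2}, the three summands are at most $\sqrt2/\ep\le\sqrt{2/\ka}$, $(2+\sqrt6)t$ and $2\sqrt2\,t$. Since $\|I+S\|^2=1+\|S\|^2$ for a skew operator $S$, we obtain \eqref{a3}.
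\end{proof}

\begin{lm}\label{lm:dir}
Let $\Om\subset X$ be a bounded open set with smooth boundary. The problem
\begin{equation}\label{aux}
\dv Y(x,\na v)=0\ \text{ in }\Om,\qquad v=0\ \text{ on }\pa\Om
\end{equation}
has a unique solution $v\in C^\infty(\overline\Om)$. It is negative in $\Om$, and on $\pa\Om$ the vector $\nu=\na v/|\na v|$ is the outer normal. With $Y_\nu=\ip{Y(x,\na v)}\nu$,
\begin{equation}\label{flux}
\int_{\pa\Om}Y_\nu=0,\qquad\int_{\pa\Om}|Y_\nu|\le2\int_{\pa\Om}\phi.
\end{equation}
\end{lm}

\begin{proof}
Let $x$ range in a compact set. Then $|g|\ge1-|\rho|$ is bounded below. By \eqref{rel} and \eqref{a2}, $A$ is bounded and positive definite uniformly in $p$. Also, $Y$ is smooth and $|Y|+|\na_xY|\le C(1+|p|)$. A divergence form equation with these properties has a unique solution of the Dirichlet problem, smooth up to the boundary (see \cite[Chapter 4]{LU} or \cite[Chapter 15]{GT}).

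We have $Y(x,\na v)=\bar A\na v-\frac12\na\phi$ with $\bar A=\int_0^1A(x,\tau\na v)\,\mathrm d\tau$. Hence
\begin{equation}\label{lin}
\dv(\bar A\na v)=\tfrac12\Delta\phi>0,
\end{equation}
and the maximum principle and Hopf's lemma apply. Finally, $Y_\nu\ge-\frac12|\na\phi|\ge-\phi$, and $Y_\nu$ has mean zero by \eqref{aux}.
\end{proof}

If $\Om$ is a ball centered at $o$, then $v=\psi/2+\text{const}$ and $Y$ is the Killing field $\bK_o$. Thus the normal velocity $Y_\nu$ preserves the volume of every set and moves balls rigidly. We shall show that it lowers the Dirichlet integral when applied to the level sets of a function. This leads to our main result.

\begin{theorem}\label{th:main}
There is an absolute constant $n_0$ with the following property. Let $X=\FF H^n$ with $\FF\in\{\mathbb C,\mathbb H\}$ and $n\ge n_0$. Let $\Om\subset X$ be open and connected, let $f:[0,\infty)\to\mathbb R$ be locally Lipschitz, and let $u\in C^2(\Om)$ be a positive solution of $\Delta u+f(u)=0$. Assume one of the following:
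\begin{itemize}
\item[(a)] $\Om$ is bounded, and $u\to0$ and $|\na u|\to c>0$ as $\dist(x,\pa\Om)\to0$;
\item[(b)] $\Om$ is a geodesic ball and $u\to0$ as $\dist(x,\pa\Om)\to0$;
\item[(c)] $\Om=X$, $f(0)=0$, $u\to0$ at infinity, and $u\cosh\dist(\cdot,q)\in L^2(X)$.
\end{itemize}
Then $u$ is a function of the distance $r$ from some point $o$, with $u'(r)<0$ for $r>0$. In cases (a) and (b), $\Om$ is a ball centered at $o$.
\end{theorem}

\begin{remark}
(i) Theorem \ref{th:intro} is contained in case (a).

(ii) The integrability condition in (c) is automatic if $f\le0$ near $0$, by comparison with the Green function.

(iii) The constant $n_0$ could be computed from Section \ref{sec:3}; we have not done so. We prove nothing for $n<n_0$ or for the Cayley plane. In $\mathbb CH^2$ even the construction in Lemma \ref{lm:pot} breaks down.
\end{remark}

The proof has three steps.
\begin{itemize}
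\item[(I)] To a solution $v$ of \eqref{aux} we associate a vector field $W$, whose divergence controls how far $v$ is from the solution in a ball (Proposition \ref{prop:key}).
\item[(II)] We solve \eqref{aux} in each set $\{u>\tau\}$ and obtain a monotonicity formula for $\int_{\{u=\tau\}}|\na u|^2Y_\nu$ (Lemma \ref{lm:mon}).
\item[(III)] In cases (a)--(c) this quantity vanishes at both ends of the range of $u$. It follows that $u$ has constant Cauchy data on a piece of a sphere, and unique continuation completes the proof.
\end{itemize}

\section{A divergence inequality}\label{sec:3}

In this section $C$ and $O(\cdot)$ involve only absolute constants; in particular they are independent of $n$. We assume $n\ge3$ from the start. We use a real orthonormal basis $(e_i)$ of $T_xX$ consisting of
\begin{itemize}
\item $e_0=\nu$;
\item the vertical vectors $e_i=\nu\mathsf u_i$, $i\in V$, where $\mathsf u_i$ are the $d-1$ imaginary units;
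\item $m$ horizontal vectors $e_i$, $i\in I$, obtained by multiplying an $\FF$-orthonormal horizontal basis by $1$ and by the imaginary units.
\end{itemize}
For horizontal $e$ we have
\begin{equation}\label{sums}
\sum_{i\in I}e_i\,e_i^*e=d\,e,\qquad\sum_{i\in I}e_i\,e^*e_i=(2-d)\,e,\qquad\sum_{i\in I}|e_i^*e|^2=d\,|e|^2.
\end{equation}

We first write every Killing field as the divergence of a skew tensor adapted to the spheres centered at $o$. Let $(K\wedge z)e=K\ip ze-z\ip Ke$ and $\dv\Xi=\sum_i(\na_{e_i}\Xi)e_i$. Set
\begin{equation}\label{defa}
\iota=4-d,\qquad J=t\Bigl(1+\frac{(d-1)\ka}D\Bigr),\qquad a=\frac{m+2(d-1)(1-tJ)}{m(m+d-2)-2(d-1)\iota}.
\end{equation}
Thus $DJ=(m+2d-2)t$ and $1-tJ=O(\ka)$. For $\bK\in\mathfrak g$ define
\begin{gather*}
B(\bK)=\frac sm\bigl[(1+\iota a)\,\nu^*N\nu+(1-\iota a)\,k-2J\im(\nu^*K)\bigr]\in\im\FF,\\
\Sigma(\bK)e=sa\,\Pi N\Pi e+(\Pi e)B(\bK),\qquad\Xi(\bK)=\frac1D\bigl(K\wedge z+\Sigma(\bK)\bigr).
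\end{gather*}
The endomorphism $\Xi(\bK)$ of $T_xX$ is skew and independent of the frame. Because of the factor $s=|z|^2$ in $\Sigma$, it is of class $C^1$ in $(x,o)$, also where $x=o$.

\begin{lm}\label{lm:pot}
For fixed $o$ and $\bK$ we have $\dv\Xi(\bK)=K$.
\end{lm}

\begin{proof}
Let $\alpha=t/D=1/H(r)$ and $L=\Pi N\nu$. Then $\dv(\alpha\nu)=1+\alpha'$ and $\alpha'=(1+s)/D-2J\alpha$. We use $\dv(K\wedge Z)=K\dv Z+\na_ZK-\na_KZ$ with $Z=\alpha\nu$, and \eqref{kill}:
\[
\dv(K\wedge\alpha\nu)=K+\alpha\Bigl[L+(t-2J)\Pi K+\nu\bigl(\nu^*N\nu+k-2J\im(\nu^*K)\bigr)\Bigr].
\]

We have $\na_e\Pi=-(e\nu^*+\nu e^*)/t$ for horizontal $e$, and $\na_e\Pi=0$ for $e\in\nu\FF$. So only horizontal derivatives contribute to $\dv(\Sigma/D)$, and functions of $r$ behave as constants. Also $\sum_Ie_i^*Ne_i=\iota(k-\nu^*N\nu)$. By \eqref{kill} and \eqref{sums},
\begin{align*}
t\dv(\Pi N\Pi)&=(m+d-2)(t\Pi K-L)-\iota\,\nu(k-\nu^*N\nu),\\
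t\dv\bigl(e\mapsto(\Pi e)\beta\bigr)&=2(d-1)\,tS-m\,\nu\beta,
\end{align*}
whenever $\na_e\beta=e^*S-S^*e$ for horizontal $e$, with $S$ horizontal. For $\beta=\nu^*N\nu$, $k$ and $2\im(\nu^*K)$ this holds with $tS=L$, $t\Pi K$ and $\Pi K+tL$, respectively.

Now add these formulas, noting that $s/D=t\alpha$. The vertical part of $\dv\Xi-K$ vanishes by the definition of $B$. The horizontal part is $\alpha(c_1L+c_2\Pi K)$, where
\begin{align*}
c_1&=1-a(m+d-2)+\tfrac{2(d-1)}m(1+\iota a-tJ),\\
c_2&=t-2J+ta(m+d-2)+\tfrac{2(d-1)}m(t-\iota at-J).
\end{align*}
By \eqref{defa}, $c_1=0$ and $tc_1+c_2=\frac2m\bigl[(m+2d-2)t-DJ\bigr]=0$.
\end{proof}

Let $v$ solve \eqref{aux}. From now on all quantities are evaluated at $p=\na v(x)$, that is, at a variable center $o=o(x)$. Let
\[
M=\na^2v-\tfrac12\na^2\psi,
\]
where the second Hessian is taken with $o$ frozen. The tensor $M$ is symmetric. For any $F(x,o)$, the chain rule gives
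\begin{equation}\label{chain}
\na_e\bigl[F(x,o(x))\bigr]=(\na_eF)_{o\text{ frozen}}+\pa_pF[Me].
\end{equation}
In particular, $M=0$ on a connected open set exactly when $o(x)$ is constant there.

Define $R=R(x)$ and $\cP$ by
\[
\Psi=\cosh^2R=\psi-2v,\qquad\cP=\sinh R\cosh R.
\]
Both are smooth and positive in $\overline\Om$. We have $R>r$ in $\Om$, while $R=r$ and $\cP=|\na v|$ on $\pa\Om$. By \eqref{chain} and \eqref{rel},
\begin{equation}\label{gradPsi}
\na_e\Psi=\pa_p\psi[Me]=\frac2{1+s}\ip{Mz}e.
\end{equation}
Finally we define the $C^1$ vector field
\[
W=H(R)\sum_i\Xi\bigl(\na_{e_i}\bK_{o(x)}\bigr)e_i,
\]
where $x\mapsto\bK_{o(x)}$ is differentiated as a function with values in the vector space $\mathfrak g$.

\begin{prop}\label{prop:key}
On $\pa\Om$ we have $\ip W\nu=-\dv_{\pa\Om}Y$. There is an absolute constant $n_0$ such that, for $n\ge n_0$, $x\in\Om$ and $\ell\in T_xX$,
\begin{equation}\label{key}
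\dv W+\cP\ip{A\ell}\ell+\ip{W-A\na\cP}\ell\ \ge\ \mathfrak c\,|M|^2+\tfrac1{100}\,\cP\ip{A\ell}\ell.
\end{equation}
Here $\mathfrak c=\mathfrak c(x,v,\na v)\ge0$ is a function independent of $\Om$, which is continuous and positive where $v<0$ and $\na v\ne0$.
\end{prop}

\begin{proof}
By \eqref{lin}, the set $\{\na v=0\}$ has empty interior. We put $\mathfrak c=0$ there; by continuity it suffices to work where $\na v\ne0$.

\smallskip\emph{Step 1: the divergence of $W$.}
Let $b_i=Me_i/\psi$. We write $P_i,\zeta_i,\chi_i,h_i,\pi_i,\fa_i$ for the quantities of Section \ref{sec:2} evaluated at $b_i$. Then $\na_{e_i}\bK_{o(x)}=\phi\psi\,\bK_i$, where $\bK_i$ has the blocks \eqref{dotK} with $b=b_i$.

By \eqref{chain}, $\na Y$ is the sum of $AM$ and of the skew derivative of a Killing field. So \eqref{aux} reads $\tr(AM)=0$. With $G=H(R)/D$ it follows that
\begin{equation}\label{W}
W=G\,(AMz+\phi\psi\,U),\qquad U=\sum_{i\in I}\Sigma(\bK_i)e_i,
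\end{equation}
and $U$ is horizontal. On $\pa\Om$ we have $Gt=1$, whence $\ip W\nu=\ip{AM\nu}\nu=-\dv_{\pa\Om}Y$.

In $\dv W$ the Hessian of $\bK_{o(x)}$ drops out, since $\Xi$ is skew. By Lemma \ref{lm:pot}, the derivatives of $\Xi$ with $o$ frozen contribute $-H(R)\tr(AM)=0$. By \eqref{chain} and \eqref{gradPsi}, what remains is
\[
\dv W=\phi\psi\sum_{i,j}\bigl\langle\pa_j\bigl[G\,(K_i\wedge z+\Sigma(\bK_i))\bigr]e_i,\,e_j\bigr\rangle,
\]
where $\pa_j=\pa_p[Me_j]$ acts with $x$, $v$ and $\bK_i$ frozen.

The vector $Gz=\nu H(R)/H(r)$ is a radial function of $p$. Hence $\pa_j(Gz)=G\,\mathcal Gb_j$, where $\mathcal G$ is the identity on $\nu^\perp$ and $\mathcal G\nu=\sigma\nu$. To find $\sigma$, note that
\[
\Lambda(s):=-\frac{\mathrm d\log H(r)}{\mathrm d\psi}=\frac{\ka^2\theta}{2s},\qquad\theta=1-\frac{2(d-1)s}D,
\]
and that $\theta/s$ is positive and decreasing in $s$. Put $T=\tanh R$ and $\varrho=\psi/\Psi\in(0,1)$. Then $1-T^2=\varrho\ka$, so $0<\Lambda(T^2)\le\varrho^2\Lambda(s)$ and
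\begin{equation}\label{sigma}
\sigma=\frac{2s\psi}{1+s}\bigl(\Lambda(s)-\Lambda(T^2)\bigr)\ge\frac{\ka\theta\,(1-\varrho^2)}{1+s}.
\end{equation}
Since $\tr(AM)=0$, the terms with $K_i\wedge z$ add up to $G\psi^{-1}\tr(AM\mathcal GM)$. Therefore
\begin{equation}\label{divW}
\dv W=G\phi\psi\Bigl[\sigma\fa_0+\sum_{i\in V\cup I}\fa_i+E_1+E_2+E_3\Bigr],
\end{equation}
where
\[
E_1=sa\sum_{i,j}\ip{\pa_j(\Pi N_i\Pi)e_i}{e_j},\qquad E_2=\sum_{i,j}\bigl\langle\pa_j\bigl[(\Pi e_i)B(\bK_i)\bigr],e_j\bigr\rangle,
\]
and $E_3$ collects the derivatives of the scalar factors $G$ and $sa$.

\smallskip\emph{Step 2: the positive terms.}
For $i\in I$ write $h_i=\mu e_i+M'e_i$, where $\mu\in\mathbb R$ and $M'$ is a symmetric trace-free endomorphism of the horizontal space. Symmetry gives $\sum_Ie_i^*h_i=m\mu$. Set
\[
n_i^2=|\chi_i|^2+|\zeta_i|^2+\ep^2|h_i|^2,\qquad\cN=\sum_{i\in I}n_i^2+|g|^2|M'|^2.
\]
Since $|\zeta|^2-\ep|\zeta||h|+\frac12\ep^2|h|^2\ge\frac16(|\zeta|^2+\ep^2|h|^2)$, we have
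\begin{equation}\label{pos}
\sum_{i\in I}\fa_i\ge\tfrac16\cN+\tfrac m2|g|^2\mu^2.
\end{equation}
We shall use the bounds
\begin{equation}\label{bds}
\begin{gathered}
m\ep^2\mu^2\le\cN,\qquad|\lambda||M'|^2\le\cN,\qquad\sum_{i\in I}\ep|h_i|\le\sqrt{m\cN},\\
|h_j|\le\sqrt\cN\quad(j\in V),\qquad|g||h_0|\le C\sqrt\cN.
\end{gathered}
\end{equation}
The first three are immediate. The last two follow from $\ip{h_j}{e_i}=\ip{b_i}{e_j}$ for $i\in I$, since $\nu^*b_i=\zeta_i+tP_i$ and $|gP_i|\le Cn_i$ by \eqref{rel}.

From \eqref{dotK} we compute
\begin{gather}
N_i':=\Pi N_i\Pi=h_ig\eta^*-\eta\bar gh_i^*,\qquad L_i:=\Pi N_i\nu=h_ig\bar\rho_0-\eta\bar\pi_i,\label{NL}\\
\nu^*N_i\nu+k_i-2t\im(\nu^*K_i)=2\im\bigl[\ka\chi_i+\zeta_ig(\bar\rho_0-t)\bigr].\notag
\end{gather}
As $\bar w-s=\ka-\bar g$, the number $B_i=B(\bK_i)$ satisfies
\begin{multline}\label{B}
mB_i=2\im\Bigl[s\ka\chi_i+t\zeta_ig(\ka-\bar g)\\
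-\frac{(d-1)s\ka}D\,(s\chi_i+t\zeta_ig-w\bar\chi_i)-\iota as\,g\eta^*h_i\Bigr].
\end{multline}
In particular,
\begin{equation}\label{B1}
\frac mtB_i=-2|g|^2\im\zeta_i+O\bigl(\ka(|\chi_i|+|\zeta_i|)+|g|\ep|h_i|\bigr)=O(|g|n_i).
\end{equation}
Since $a=O(1/m)$ and $|N_i'|\le C|g|\ep|h_i|$, each of the two parts of $U$ obeys the bound
\begin{equation}\label{U}
|U|\le C\,t\,|g|\sqrt{\cN/m}.
\end{equation}
Moreover $\pa_js=2t\re\zeta_j$ and $|\pa_j\log H(R)|\le\Lambda(s)\psi|P_j|\le|\zeta_j|/t$. So $\pa_j\log G$ and $\pa_j\log(sa)$ are $O(|\zeta_j|/t)$, and
\begin{equation}\label{E3}
|E_3|\le C\cN/\sqrt m.
\end{equation}

\smallskip\emph{Step 3: the term $E_1$.}
We have $t\,\pa_j\Pi=-(h_j\nu^*+\nu h_j^*)$. Hence
\begin{multline*}
\frac{E_1}{ta}=\re\sum_{i,j\in I}\bigl(e_j^*h_j\,L_i^*e_i-e_j^*L_i\,h_j^*e_i\bigr)\\
-\re\sum_{i\in I,\,j\notin I}e_j^*\nu\,h_j^*N_i'e_i-\re\sum_{i\notin I,\,j\in I}e_j^*N_i'h_j\,\nu^*e_i.
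\end{multline*}
The last two sums are $O(\sqrt m\,\cN)$ by \eqref{bds}. The part $-\eta\bar\pi_i$ of $L_i$ also contributes $O(\sqrt m\,\cN)$, by \eqref{sums}, \eqref{bds} and $|\pi_i|\le Cn_i$.

For the part $h_ig\bar\rho_0$, let $S=\sum_{i,j\in I}h_j^*e_i\,e_j^*h_i$. Conjugation exchanges $i$ and $j$, so $S$ is real. This part therefore contributes $a\lambda(m^2\mu^2-S)$ to $E_1$. By \eqref{sums},
\[
S=(2-d)m\mu^2+O(|M'|^2),
\]
the mixed terms being multiples of $\tr M'=0$. Thus
\begin{equation}\label{E1}
E_1=a\,m(m+d-2)\,\lambda\mu^2+O(\cN/\sqrt m).
\end{equation}

\smallskip\emph{Step 4: the term $E_2$.}
Let $B_{ji}=\pa_jB(\bK_i)\in\im\FF$. We have
\begin{multline}\label{E2a}
E_2=\frac12\re\sum_{i,j\in I}e_j^*e_i\,(B_{ji}-B_{ij})\\
+\frac{m\mu}t\sum_{i\in V}\ip{B_i}{\mathsf u_i}-\frac1t\re\sum_{i\in I,\,j\notin I}e_j^*\nu\,h_j^*e_i\,B_i.
\end{multline}
The third term is $O(\cN/m)$ by \eqref{bds} and \eqref{B1}.

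For the first term, consider the one-form $\phi^{-1}B(\mathrm d\bK_o)$ in the variable $p$. Its value on $Me_i$ is $\psi B_i$, and its exterior derivative has the value $\psi(B_{ji}-B_{ij})$ on $(Me_j,Me_i)$. The form is read off from \eqref{B}, using
\[
\psi\chi=\mathrm d(\psi g),\qquad t\zeta=z^*\mathrm dz,\qquad s\,\eta^*h=s\,\mathrm d\bar w-\bar w\,z^*\mathrm dz.
\]
In it, $\psi$ appears only through $\psi g$, and the other coefficients are functions of $(s,w)$ with bounded derivatives. The forms $\mathrm ds$, $\mathrm dw$, $\chi$ and $\zeta$ are $O(n_i)$ on $Me_i$. Further, $\mathrm d(z^*\mathrm dz)$ equals $2\im(h_j^*h_i)+O(n_in_j)$ on $(Me_j,Me_i)$, and $\ka|h_i||h_j|\le n_in_j$. Consequently,
\[
m(B_{ji}-B_{ij})=4\,(\iota a\lambda-|g|^2)\im(h_j^*h_i)+O(n_in_j);
\]
recall that $\iota\ne0$ only if $\FF=\mathbb C$. Each row of the matrix $(e_j^*e_i)$ has $d$ nonzero entries. As in Step 3,
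\[
\re\sum_{i,j\in I}e_j^*e_i\im(h_j^*h_i)=-(d-1)m\mu^2+O(|M'|^2).
\]
So the first term of \eqref{E2a} equals $2(d-1)(|g|^2-\iota a\lambda)\mu^2+O(\cN/m)$.

For the second term we use the following consequence of \eqref{rel}:
\[
\im(t\chi\bar g+w\bar g\zeta)=2\lambda\im\zeta-t\im(h^*\eta\bar g).
\]
With \eqref{elem}, \eqref{a1} and \eqref{a2}, it gives
\[
|g|^2|\im\zeta|\le(\sqrt2|g|+C\ep^2)\sqrt{\fa}+C\ep|h|.
\]
Hence, for $i\in V$, by \eqref{B1} and \eqref{bds},
\begin{align*}
\frac{m|\mu|}t|B_i|&\le2(\sqrt2|g|+C\ep^2)|\mu|\sqrt{\fa_i}+C\ep|\mu|\sqrt\cN\\
&\le\frac{\fa_i}{1+\ep^2}+2|g|^2\mu^2+\frac{C\cN}{\sqrt m}.
\end{align*}
Since $V$ has $d-1$ elements, the multiples of $|g|^2\mu^2$ cancel, and
\begin{equation}\label{E2}
E_2\ge-2(d-1)\iota a\,\lambda\mu^2-\frac1{1+\ep^2}\sum_{i\in V}\fa_i-\frac{C\cN}{\sqrt m}.
\end{equation}

By \eqref{defa}, the multiples of $\lambda\mu^2$ in \eqref{E1} and \eqref{E2} add up to
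\[
(m+O(\ka))\,\lambda\mu^2\ge-\tfrac m2|g|^2\mu^2-C\cN/m.
\]
This is compensated by \eqref{pos}. From \eqref{divW} and \eqref{E3} we conclude that, for $m$ large,
\begin{equation}\label{divW2}
\dv W\ge G\phi\psi\Bigl[\sigma\fa_0+\frac{\ep^2}2\sum_{i\in V}\fa_i+\frac\cN7\Bigr].
\end{equation}

\smallskip\emph{Step 5: the mixed term.}
By \eqref{gradPsi}, $\na\cP=\frac{1+T^2}{T(1+s)}Mz$. Together with \eqref{W}, this gives
\[
W-A\na\cP=-\delta\psi\,Ab_0+G\phi\psi\,U,\qquad\delta=\frac tT\Bigl(\frac{1+T^2}{1+s}-\frac{D(T^2)}{D(s)}\Bigr).
\]
Here $0\le\delta\le\ka(1-\varrho)/(1+s)$ and $G\cP\ge\Psi$. We use \eqref{sigma} and the inequality $y(1-y)/(1+y)\le(\sqrt2-1)^2$, with $y=s$ and with $y=\varrho$:
\begin{align*}
\frac{\delta^2\psi\,Q}{G\cP\sigma}&\le\frac{\ka\,Q}{\theta(1+s)}\cdot\frac{\varrho(1-\varrho)}{1+\varrho}\\
&\le\frac{(\sqrt2-1)^2}\theta\Bigl[1+\bigl(\sqrt2+\tfrac{15}2(\sqrt2-1)\bigr)^2\Bigr]<\frac{3.7}\theta.
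\end{align*}
As $\theta=1-O(1/m)$, this is less than $4\,(49/50)^2$ for $m$ large. Then \eqref{a3} yields
\[
\delta\psi\,|\ip{Ab_0}\ell|\le\tfrac{49}{50}\,\phi\bigl(G\psi\sigma\fa_0+\cP\fa(\ell)\bigr).
\]
Next, $|g||\Pi\ell|\le\sqrt{2\fa(\ell)}$ by \eqref{a2}, and $t^2G\psi\le2\cP$. So \eqref{U} gives
\[
G\phi\psi\,|\ip U\ell|\le\frac{C\phi}{\sqrt m}\bigl(G\psi\,\cN+\cP\fa(\ell)\bigr).
\]
By \eqref{divW2}, for $m$ large the left-hand side of \eqref{key} is therefore at least
\[
\frac\phi{100}\Bigl[G\psi\Bigl(\sigma\fa_0+\ep^2\sum_{i\in V}\fa_i+\cN\Bigr)+\cP\fa(\ell)\Bigr].
\]
The expression in round brackets is a positive definite quadratic form in $M$, which depends continuously on $(x,v,\na v)$. This proves \eqref{key}.
\end{proof}

\section{Symmetry and stability for Serrin's problem: the proof}\label{sec:4}

We now assume $n\ge n_0$. Step (II) is carried out for Morse functions, which need not solve any equation.

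\begin{lm}\label{lm:mon}
Let $u$ be a smooth Morse function on the closure of a bounded smooth open set. Assume that $u>\tau_0$ inside, and that $u=\tau_0$ and $\na u\neq0$ on the boundary. For a regular value $\tau\ge\tau_0$, let $v^\tau$ solve \eqref{aux} in $\Om_\tau=\{u>\tau\}$, and let $Y$, $A$, $M$, $\cP$ refer to $v^\tau$. Then there is a positive $\omega\in C^\infty(\overline{\Om_\tau})$, equal to $|\na u|$ on $\pa\Om_\tau$, such that the quantities
\[
F(\tau)=\int_{\pa\Om_\tau}|\na u|^2Y_\nu,\qquad\cI(\tau)=\int_{\Om_\tau}\Bigl(2\omega\,\mathfrak c\,|M|^2+\frac{\cP\ip{A\na\omega}{\na\omega}}{50\,\omega}\Bigr)
\]
satisfy, for every continuous $f$,
\begin{equation}\label{mon}
\int_{\tau_0}^\infty\cI(\tau)\,\mathrm d\tau\le F(\tau_0)+4\sup_{\Om_{\tau_0}}|\Delta u+f(u)|\int_{\Om_{\tau_0}}\phi\,|\na u|.
\end{equation}
\end{lm}

\begin{proof}
By the implicit function theorem, $v^\tau$ depends smoothly on the regular value $\tau$. The function $\xi=\pa_\tau v^\tau$ solves
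\[
\dv(A\na\xi)=0\ \text{ in }\Om_\tau,\qquad\xi=|\na v^\tau|/|\na u|\ \text{ on }\pa\Om_\tau,
\]
so it is positive. We take $\omega=\cP/\xi$.

Since $\dv Y=0$, we have
\begin{equation}\label{Fbulk}
F(\tau)=\int_{\Om_\tau}\ip Y{\na|\na u|^2}.
\end{equation}
Differentiating this formula gives
\[
F'(\tau)=\int_{\pa\Om_\tau}\bigl(\omega^2\ip{A\na\xi}\nu-2\ip Y{\na|\na u|}\bigr).
\]
If $\mathcal H$ is the mean curvature of $\pa\Om_\tau$, then $-\Delta u=\pa_\nu|\na u|+\mathcal H|\na u|$ there. The tangential divergence theorem and Proposition \ref{prop:key} give
\[
\int_{\pa\Om_\tau}\ip Y{\na|\na u|}=\int_{\pa\Om_\tau}\bigl(\omega\ip W\nu-Y_\nu\Delta u\bigr).
\]
Hence
\[
F'(\tau)=2\int_{\pa\Om_\tau}Y_\nu\Delta u-\int_{\Om_\tau}\dv\bigl(2\omega W-\omega^2A\na\xi\bigr).
\]
With $\ell=\na\log\omega$ we have $\omega\na\xi=\na\cP-\cP\ell$. The last integrand is therefore $2\omega$ times the left-hand side of \eqref{key}. Using \eqref{flux}, and the fact that $f(u)$ is constant on $\pa\Om_\tau$, we get
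\[
\cI(\tau)\le-F'(\tau)+4\sup|\Delta u+f(u)|\int_{\pa\Om_\tau}\phi.
\]

There are finitely many critical values, and $F=0$ above $\max u$. So \eqref{mon} follows from the coarea formula, once we know that $F$ has no jump at a critical value $\tau_*$. The set $\{u=\tau_*\}$ is a smooth hypersurface off finitely many points, which have zero capacity. Hence $H^1_0(\Om_{\tau_*})$ is both the closure of $\bigcup_{\tau>\tau_*}H^1_0(\Om_\tau)$ and the intersection $\bigcap_{\tau<\tau_*}H^1_0(\Om_\tau)$. Since $Y$ is Lipschitz and strongly monotone in $p$, the functions $v^\tau$ converge in $H^1$, from either side, to the weak solution of \eqref{aux} in $\Om_{\tau_*}$. By \eqref{Fbulk}, the one-sided limits of $F$ agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
\emph{Step 1: approximation.} We construct Morse functions $u_k\to u$ in $C^2_{\rm loc}(\Om)$ and numbers $\tau_k\to0$ such that the corresponding quantities $\cI_k$ satisfy
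\begin{equation}\label{small}
\int_{\tau_k}^\infty\cI_k(\tau)\,\mathrm d\tau\to0.
\end{equation}

In case (b), choose $q$ to be the center of $\Om$. The solution $v$ of \eqref{aux} in $\Om$ then has $o(x)\equiv q$, so $Y\equiv0$. By Schauder theory $u\in C^{2}(\overline\Om)$. The function $u-v/k$ is positive in $\Om$ and has nonzero gradient on $\pa\Om$. We approximate it in $C^2(\overline\Om)$ by a smooth Morse function $u_k$ vanishing on $\pa\Om$. Then $F_k(0)=0$, and \eqref{mon} gives \eqref{small} with $\tau_k=0$.

In cases (a) and (c), fix $\delta>0$; in case (c) put $c=0$. Approximate $u$ in $C^2$ by Morse functions near the compact set $\{u\ge\delta/2\}$. By \eqref{flux},
\[
|F(\tau_0)|\le2\sup_{\pa\Om_{\tau_0}}\bigl||\na u|^2-c^2\bigr|\int_{\pa\Om_{\tau_0}}\phi
\]
holds for each approximating function. Average \eqref{mon} over $\tau_0\in(\delta,2\delta)$. Along the approximation, the upper limit of $\int_{2\delta}^\infty\cI$ is at most
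\[
e(\delta)=\frac2\delta\,\sup_{S_\delta}\bigl||\na u|^2-c^2\bigr|\int_{S_\delta}\phi\,|\na u|,\qquad S_\delta=\{\delta\le u\le2\delta\}.
\]
In case (a), testing the equation with $\min\{(u-\delta)^+,\delta\}$ gives $\int_{S_\delta}|\na u|^2\le C\delta$. Since $|\na u|\to c>0$ uniformly on $S_\delta$, we have $e(\delta)\to0$. In case (c) we have $|\Delta u|\le Cu$, so $|\na u|\le Cu$ by Harnack's inequality and gradient estimates on unit balls. Thus $e(\delta)\le C\int_{S_\delta}\phi u^2\to0$. A diagonal choice gives \eqref{small}.

\smallskip\emph{Step 2: a spherical piece of a level set.} Take a point where $\na u\ne0$, and local coordinates $(y,u)$ near it. By \eqref{small}, after passing to a subsequence, $\cI_k(\tau)\to0$ for almost every $\tau>0$. Fix such a $\tau$, close to the value of $u$ at that point and regular for every $u_k$. Let
\[
O=\{|y|<\delta,\ \tau<u<\tau+\delta\},\qquad\Gamma=\{|y|<\delta,\ u=\tau\},
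\]
with $\delta$ small. Define $O_k$ and $\Gamma_k$ in the same way from $u_k$. They are the images of $O$ and $\Gamma$ under diffeomorphisms that tend to the identity in $C^2$.

Let $v_k$ and $\omega_k$ be the functions of Lemma \ref{lm:mon} for the set $\{u_k>\tau\}$. These sets lie in a fixed compact set, so the $v_k$ are uniformly bounded by \eqref{lin}. They satisfy uniform interior estimates of all orders, and uniform $C^{1,\alpha}$ estimates up to $\Gamma_k$ \cite{LU,Li}. A subsequence converges to a solution $v\le0$ in $O$ that vanishes on $\Gamma$. By \eqref{lin}, the strong maximum principle and Hopf's lemma, $v<0$ in $O$ and $\na v\ne0$ on $\Gamma$. After decreasing $\delta$, the functions $\cP_k\ge|\na v_k|$ are bounded below on $O_k$ by a positive constant.

Since $\cI_k(\tau)\to0$, we obtain $\int_{O_k}|\na\sqrt{\omega_k}|^2\to0$. By the Poincar\'e and trace inequalities there are constants $a_k$ with $\sqrt{\omega_k}-a_k\to0$ in $L^2(O_k)$ and in $L^2(\Gamma_k)$. As $\omega_k=|\na u_k|$ on $\Gamma_k$, it follows that $|\na u|$ is constant on $\Gamma$ and that $a_k$ has a positive limit.

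Now $\int_{O_k}\omega_k\,\mathfrak c\,|M_k|^2\to0$ forces $M=0$ in $O$. So $o(x)\equiv o$ is constant in $O$, and $v=\psi/2+\text{const}$. Therefore $\Gamma$ is an open subset of a sphere centered at $o$, on which $u$ and $|\na u|$ are constant.

\smallskip\emph{Step 3: conclusion.} Let $Z$ be a Killing field vanishing at $o$. The function $Zu\in W^{2,2}_{\rm loc}(\Om)$ satisfies $|\Delta(Zu)|\le C|Zu|$. On $\Gamma$ we have $Zu=0$ and
\begin{equation}\label{rot}
\ip{\na(Zu)}{\na u}=\tfrac12Z|\na u|^2,
\end{equation}
which vanishes there. So $Zu$ has zero Cauchy data on $\Gamma$. By unique continuation for such differential inequalities \cite{Ar}, $Zu\equiv0$ in $\Om$.

The isotropy group of $o$ is transitive on the spheres centered at $o$. Hence $u$ is locally constant on the intersection of $\Om$ with each of them. Since $u$ is positive in $\Om$ and tends to $0$ at $\pa\Om$, every such sphere that meets $\Om$ lies in $\Om$. Thus $u=u(r)$, and $\Om$ is a ball, an annulus (possibly a punctured ball), or $X$.

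The function $\mathcal E=\frac12u'^2+\int_0^uf$ satisfies $\mathcal E'=-H(r)u'^2$, so it is strictly decreasing. This excludes the annulus in case (a), where $\mathcal E$ would equal $c^2/2$ at both ends. It also shows that, if $u'(r_0)=0$, then $u$ never returns to the value $u(r_0)$, so that $u<u(r_0)$ for $r>r_0$. Hence $u$ has its maximum at $o$ and no local minimum, and $u'\le0$. Finally, $u''\ne0$ wherever $u'=0$, by uniqueness for the ordinary differential equation. Therefore $u'<0$ for $r>0$.
\end{proof}

We now prove the stability estimate. Its constant depends on the same kind of data as in \cite{CMV}, but it is obtained by compactness and is not explicit.

\begin{corollary}\label{cor:stab}
Let $\Om\subset\FF H^n$, $n\ge n_0$, be a bounded domain of class $C^{2,\alpha}$. Let $f$ be locally Lipschitz with $f(0)\ge0$, and let $u\in C^{2,\alpha}(\overline\Om)$ solve \eqref{s1}.

Then there are concentric balls $B_{r_i}\subset\Om\subset B_{r_e}$ with
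\[
r_e-r_i\le C\,[u_\nu]_{\pa\Om}.
\]
Here $C$ depends only on the space, on $f$, on upper bounds for $\max u$ and for the diameter and the $C^{2,\alpha}$ regularity of $\Om$, and on a positive lower bound for $|u_\nu|$.
\end{corollary}

\begin{proof}
Otherwise there are $\Om_j$ and $u_j$ with the same bounds such that $r_e-r_i>j\,[(u_j)_\nu]_{\pa\Om_j}$ for every admissible pair of balls. Up to isometries and a subsequence, they converge in $C^2$ to a solution of \eqref{s1}--\eqref{s2}; the limit is positive because $f(0)\ge0$. By Theorem \ref{th:main}, it is a radial function $u$ in a ball $B_R(o)$, with $u'<0$ on $(0,R]$ and $u''(0)<0$.

After small translations, $\pa\Om_j$ is a graph $r=\varphi_j$ over the unit sphere of $T_oX$, with $\varphi_j$ orthogonal to the linear functions. Among the Killing fields of unit norm that vanish at $o$, let $Z_j$ maximize $\delta_j=\max|Z_ju_j|$. On $\pa\Om_j$ we have $Zu_j=-\pa_ru_j\,Z\varphi_j$ for each such field $Z$. Hence $0<\operatorname{osc}\varphi_j\le C\delta_j$, and so $[(u_j)_\nu]_{\pa\Om_j}=o(\delta_j)$.

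Write $\na f(u_j)=c_j\na u_j$ with $c_j$ uniformly bounded. By \eqref{rot}, $y_j=Z_ju_j/\delta_j$ solves
\[
\Delta y_j+c_jy_j=0\ \text{ in }\Om_j,\qquad\pa_\nu y_j=\frac{(u_j)_{\nu\nu}}{(u_j)_\nu}\,y_j+o(1)\ \text{ on }\pa\Om_j.
\]
The data are bounded, so the $y_j$ are bounded in $H^1$ and in a H\"older norm. A subsequence converges uniformly to a function $y$ with $\max|y|=1$ and
\[
\Delta y+f'(u)y=0\ \text{ in }B_R,\qquad\pa_ry=(u''/u')\,y\ \text{ on }\pa B_R.
\]
Here we used that $c_j\na u_j\rightharpoonup\na f(u)$. The spherical means of $y$ vanish, and $y|_{\pa B_R}$ is orthogonal to the linear functions.

The Laplacians of the spheres centered at $o$ have a common basis of eigenfunctions, consisting of spherical harmonics. In degree $l$ their eigenvalues satisfy
\[
\lambda(r)\ge\frac{lm+\ka\,l(l+d-2)}{\sinh^2r},
\]
with equality for $l=1$ (see \cite[Section 2]{Si}). A coefficient $\hat y$ of $y$ in this basis solves
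\[
\hat y''+H\hat y'+(f'(u)-\lambda)\hat y=0,
\]
and $u'$ solves the same equation with $\lambda=\lambda_1=-H'$. If $l=1$, then $\hat y(R)=\hat y'(R)=0$, so $\hat y=0$. If $l\ge2$, then $\lambda>\lambda_1$. An integration by parts, using $(\hat y/u')'(R)=0$, gives
\[
\int_{B_R}\Bigl(u'^2\,\bigl|(\hat y/u')'\bigr|^2+(\lambda-\lambda_1)\,\hat y^2\Bigr)=0,
\]
so again $\hat y=0$. Thus $y=0$, a contradiction.
\end{proof}

\begin{remark}
Proposition \ref{prop:key} also yields Aleksandrov's theorem in the same spaces. If a bounded smooth domain $\Om$ has boundary of constant mean curvature $\mathcal H$, then
\[
\int_\Om\dv W=-\int_{\pa\Om}\dv_{\pa\Om}Y=-\mathcal H\int_{\pa\Om}Y_\nu=0.
\]
By \eqref{key} with $\ell=0$, we get $M\equiv0$, and $\Om$ is a ball.
\end{remark}

\end{document}
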